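# Dimension and measure of minimal sets for groups of $C^2$ circle diffeomorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** He, Jiao and Xu developed a dimension theory for Cantor minimal sets of finitely generated groups of real-analytic circle diffeomorphisms. We extend it to all finitely generated groups of class $C^2$. For such a minimal set we prove:

1. The box dimension exists and equals the Hausdorff dimension, as they conjectured.
2. This dimension equals the dynamical critical exponent exactly when the group is locally discrete.
3. The dimension is positive and the Lebesgue measure is zero.
4. A parabolic fixed point of multiplicity $k+1$ forces the dimension to exceed $k/(k+1)$.

Item (3) answers a question of Ghys and Sullivan. Its proof also answers their companion question: minimal actions of finitely generated $C^2$ groups are Lebesgue ergodic. The main new tool is an orthogonality property of shortest words entering an interval.

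## 1. Introduction

### 1.1. Overview and the main theorem

A group $G$ of circle homeomorphisms without finite orbits has a unique minimal set $\Lambda$, which is either the circle or a Cantor set [Na11, Theorem 2.1.1]. In the second case $\Lambda$ is called *exceptional*, and the components of its complement are called *gaps*. The model is the limit set of a finitely generated Fuchsian group of the second kind, whose dimension is the critical exponent of the group.

For groups of diffeomorphisms, He, Jiao and Xu [HJX] introduced the *dynamical critical exponent*
$$\delta(G)=\lim_{\varepsilon\to0^+}\limsup_{n\to\infty}\frac1n\log\#\{g\in G:\exists x\in\Lambda,\ g'|_{B(x,\varepsilon)}\ge e^{-n}\}$$
and proved the following.

**Theorem 1.1** (He–Jiao–Xu). *If $G\subset\mathrm{Diff}^\omega_+(\mathbb S^1)$ is finitely generated and has an exceptional minimal set $\Lambda$, then $\dim_{\rm B}\Lambda=\dim_{\rm H}\Lambda=\delta(G)\in\,]0,1[$. This number exceeds $k/(k+1)$ if some element has a parabolic fixed point of multiplicity $k+1$ in $\Lambda$.*

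Their proof uses the virtual freeness of $G$ and the expansion property $(\Lambda\star)$ of Deroin, Kleptsyn and Navas [DKN09, DKN18]. For smooth groups, the first can fail [GS] and the second is not known. We use neither.

As in [HJX], we call $G$ *locally discrete* if no sequence of distinct elements converges to the identity in the $C^1$ topology on an open interval meeting $\Lambda$. Let $\mathrm{Cov}(\Lambda,r)$ be the least number of intervals of length $r$ that cover $\Lambda$.

**Main Theorem.** *Let $G\subset\mathrm{Diff}^2_+(\mathbb S^1)$ be finitely generated, with an exceptional minimal set $\Lambda$. Put $\alpha=\dim_{\rm H}\Lambda$.*

1. *There is $C$ such that $\mathrm{Cov}(\Lambda,r)\le Cr^{-\alpha}$ for $0<r\le1$. In particular, $\dim_{\rm B}\Lambda$ exists and equals $\alpha$.*
2. *If $G$ is locally discrete, then $\delta(G)=\alpha$. Otherwise $\delta(G)=+\infty$.*
3. *We have $\alpha>0$, and $\Lambda$ has zero Lebesgue measure.*
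4. *Let $g\in G$ fix $x\in\Lambda$, and let $k>0$. Suppose that $0<|g(z)-z|\le C|z-x|^{k+1}$ for $z$ near $x$, on a side from which $\Lambda$ accumulates at $x$. Then $\alpha>k/(k+1)$.*
5. *If $\alpha<1$, or if the generators have Dini continuous second derivatives, then there are finitely many orbits of gaps.*

Item (1) proves the conjecture of [HJX, §1.2] for finitely generated groups. The equality in (2) was known in class $C^2$ for locally discrete groups that are word-hyperbolic and satisfy $(\Lambda\star)$ [HJX, §4].

Item (3) answers a question of Ghys and Sullivan [Na18, Question 14]. The answer was known for Markov minimal sets [CC], under $(\Lambda\star)$ [DKN09], for analytic groups [DKN18], and for actions of Thompson's group $T$ [Cz]. Item (5) answers a question of Hector [Na18, Question 15] in every class $C^{2+\varepsilon}$. The analytic case is due to [DKN18].

### 1.2. Behind the main theorem

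**Finite generation.** The conjecture in [HJX] is stated without this hypothesis, but it is needed. See Remark 7.1.

**Regularity.** The inequality $\alpha<1$ of Theorem 1.1 cannot be extended, since [HJX] contains a $C^\infty$ example with $\alpha=1$. Zero measure takes its place in (3). We do not reprove the strict inequality for analytic groups. We also leave Hector's question open when $\alpha=1$ and the Dini condition fails.

**Discreteness.** Analytic groups with an exceptional minimal set are always locally discrete. The smooth actions of Thompson's group in [GS] are not. Thus both cases of (2) occur.

### 1.3. An application: ergodicity of minimal actions

The proof of (3) applies to any invariant measurable subset of $\Lambda$. It therefore settles a second question of Ghys and Sullivan [Na18, Question 17].

**Theorem 1.2.** *If a finitely generated subgroup of $\mathrm{Diff}^2_+(\mathbb S^1)$ acts minimally, then it is ergodic with respect to Lebesgue measure.*

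For one diffeomorphism this is the Katok–Herman theorem. It was also known for expanding actions, and more generally under property $(\star)$ [DKN09]. That property has been established for several classes of groups [DKN18, FK, A+, Cz].

### 1.4. Key ingredients

**First-entry chains.** Given an interval $I$ and a point $w$, take a shortest word whose image of $I$ contains $w$. After $k$ letters, we replace the current image of $I$ by the component containing it in the union of *all* images under words of length at most $k$. These components are nested or disjoint, and they carry an orthogonal system of Haar functions.

**Transport of density.** We follow a weighted density of an invariant set along this word. The weight is chosen so that Möbius maps cause no error. The remaining error at each step is an oscillation of the second derivative multiplied by an oscillation of the set. Both factors satisfy square function estimates.

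**Counting gaps.** The gaps of one orbit produce iterated function systems inside $\Lambda$, so $\alpha$ controls their number. When $\alpha<1$, this count and the chains show that there are finitely many orbits. Together with zero measure, this bounds the box dimension.

Several supporting ideas are borrowed. Comparison with Möbius maps is classical in one-dimensional dynamics [MS], and was used for group actions in [FK, A+]. The passage from gaps to box dimension follows the scheme of Bishop and Jones [BJ] for Kleinian groups. Our iterated function systems resemble those of [HJX, §4.2]. The study of gap stabilizers adapts arguments of Duminy and Hector; see [Na11, Chapter 3].

### Organization

Section 2 contains the analytic estimates, and Section 3 introduces the chains. Sections 4, 5 and 6 treat Lebesgue measure, gaps and the critical exponent. Section 7 concludes the proofs.

### Notation and conventions

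An interval of $\mathbb S^1=\mathbb R/\mathbb Z$ is a proper arc, identified with a lift to $\mathbb R$. We write $|E|$ for Lebesgue measure, $\phi_T$ for the mean of a function $\phi$ on $T$, and $cT$ for the concentric interval of length $c|T|$. An interval has *class $j$* if its length lies in $]2^{-j-1},2^{-j}]$.

Throughout, $G\subset\mathrm{Diff}^2_+(\mathbb S^1)$ has a finite symmetric generating set $\mathcal S$ containing the identity. Constants in $\ll$, $\asymp$ and $O(\cdot)$ may depend on $\mathcal S$. We set
$$\omega(t)=t+\max_{s\in\mathcal S}\sup_{|x-y|\le t}|s''(x)-s''(y)|.$$
The Dini condition means $\sum_j\omega(2^{-j})<\infty$.

## 2. Preliminaries

### 2.1. Distortion estimates

Let $\varkappa(g,V)=\sup_{x,y\in V}|\log g'(x)-\log g'(y)|$. Put $M=1+\max_{s\in\mathcal S}\|s''/s'\|_\infty$ and $c_0=1/(Me^{M+1})$. The first lemma is a form of the Schwartz–Sacksteder estimate.

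**Lemma 2.1.** *Let $g_k=s_k\cdots s_1$ with $s_i\in\mathcal S$. Let $J\subset V$ be intervals with $|V|\le(1+u)|J|$, and put $\sigma=\sum_{0\le k<n}|g_kJ|$. If $\sigma\le1$ and $u\sigma\le c_0$, then*
$$\varkappa(g_k,V)\le M\sigma(1+ue^{M+1})\le M+1\qquad(k\le n).$$

*Proof.* If this holds for all $i<k$, then $|g_iV|\le(1+ue^{M+1})|g_iJ|$ for these $i$. Now use $\varkappa(g_k,V)\le M\sum_{i<k}|g_iV|$. ∎

For a continuous function $\phi$ and an interval $T$, define
$$\beta_\phi(T)=\sup_{x\ne y\in T}\frac{\left|\int_x^y(\phi-\phi_T)\right|}{|T|^{3/4}|x-y|^{1/4}}.$$
This is at most the oscillation of $\phi$ on $T$. For $T'\subset T$, the definition gives
$$|\phi_{T'}-\phi_T|+\beta_\phi(T')\le3(|T|/|T'|)^{3/4}\beta_\phi(T).\tag{2.1}$$

For $z\in I=\,]a,b[$, write $L=\,]a,z[$ and $R=\,]z,b[$, and put
$$d=\min(|L|,|R|),\qquad\rho_I(z)=|L|^{-1}+|R|^{-1}.$$
Then $1/d\le\rho_I(z)\le2/d$ and $\rho_I(z)\ge4$. Enlarging $I$ decreases $\rho_I(z)$.

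**Lemma 2.2.** *Let $s\in\mathcal S$, $\phi=s''$ and*
$$N(x)=\frac1{x-z}-\frac{s'(z)}{s(x)-s(z)}.$$
*Then*
$$N(a)=\frac{\phi_L}{2s'(z)}+O(\beta_\phi(L)+|I|),\qquad N(b)=\frac{\phi_R}{2s'(z)}+O(\beta_\phi(R)+|I|),\tag{2.2}$$
*and*
$$s'(z)\rho_{sI}(sz)\le\rho_I(z)\exp\big(Cd\,\omega(|I|)\big).\tag{2.3}$$

*Proof.* We have
$$|R||sR|\,N(b)=\int_z^b\!\!\int_z^x\phi(y)\,dy\,dx=|R|^2\big(\tfrac12\phi_R+O(\beta_\phi(R))\big),$$
and $|R|/|sR|=1/s'(z)+O(|I|)$. The same computation on $L$ completes (2.2). Finally,
$$s'(z)\rho_{sI}(sz)-\rho_I(z)=N(a)-N(b)=O(\omega(|I|)),$$
which gives (2.3). ∎

### 2.2. Square function estimates

Call an indexed family of open intervals *separated* if each point belongs to at most $10$ members of any one class.

We use two dyadic systems: the standard one and its translate by $1/3$. Their endpoints of generation $j$ are at least $2^{-j}/3$ apart. Hence each open interval $T$ with $|T|\le1/3$ lies in an interval $Q(T)$ of one system with $|Q(T)|<6|T|$. On a separated family, the map $T\mapsto Q(T)$ has bounded multiplicity. Such a family has boundedly many members longer than $1/3$, and these can be ignored in the next two proofs.

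Let $\mathcal D_j(Q)$ be the set of $2^j$ descendants of $Q$ of relative generation $j$. Write $\Delta_P\phi=\phi_{P^-}-\phi_P$, where $P^-$ is the left half of $P$. The first estimate is of the type proved by Dorronsoro [Do].

**Lemma 2.3.** *For a separated family, $\sum_T|T|\beta_\phi(T)^2\ll\|\phi\|_\infty^2$.*

*Proof.* Expand $\phi-\phi_Q$ in Haar functions on a dyadic interval $Q$. The integral over $[x,y]$ of the terms of generation $j$ has absolute value at most
$$\min(|x-y|,2^{-j}|Q|)\max_{P\in\mathcal D_j(Q)}|\Delta_P\phi|.$$
Thus $\beta_\phi(Q)\le\sum_j2^{-3j/4}\max_{P\in\mathcal D_j(Q)}|\Delta_P\phi|$. By Cauchy–Schwarz,
$$|Q|\beta_\phi(Q)^2\ll\sum_j2^{-j/4}\sum_{P\in\mathcal D_j(Q)}|P|(\Delta_P\phi)^2.$$
Sum over $Q$, and apply Parseval's identity and (2.1). ∎

For a bounded measurable function $f\ge0$, define
$$\gamma_f(T)=\sup_\psi\frac1{|T|}\left|\int_Tf\psi\right|.$$
Here $\psi$ ranges over the functions on $\overline T$ that have mean zero, vanish at both endpoints, and satisfy $|\psi(x)-\psi(y)|\le(|x-y|/|T|)^{1/4}$. It is essential that the next bound is quadratic in $\lambda$.

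**Lemma 2.4.** *Let $\lambda>0$. If every member $T$ of a separated family satisfies $f_{\frac14T}\le\lambda$, then*
$$\sum_T|T|\min(\lambda,\gamma_f(T))^2\ll\lambda^2.$$

*Proof.* We treat each dyadic system separately. The interval $Q=Q(T)$ has a descendant $P\in\mathcal D_6(Q)$ contained in $\frac14T$, and $f_P\le16\lambda$. Call $Q$ *high* if $f_Q>32\lambda$, and *low* otherwise.

*High intervals.* The function $\Psi(t)=\max(0,2-t/(16\lambda))$ is convex and takes values in $[0,2]$ for $t\ge0$. Hence
$$D(Q)=2^{-6}\sum_{P\in\mathcal D_6(Q)}\Psi(f_P)-\Psi(f_Q)$$
is nonnegative for every dyadic $Q$. Telescoping over generations gives $\sum_Q|Q|D(Q)\le12$. Each high $Q(T)$ has $D(Q)\ge2^{-6}$. So these intervals have bounded total length, and they contribute $O(\lambda^2)$.

*Low intervals.* Extend a test function $\psi$ by zero to $Q$. For $P\in\mathcal D_j(Q)$ we have $|\Delta_P\psi|\ll2^{-j/4}$. Therefore
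$$\gamma_f(T)\ll\sum_j2^{-j/4}m_j,\qquad m_j=2^{-j}\sum_{P\in\mathcal D_j(Q)}|\Delta_Pf|.$$
We omit the terms with $f_P=0$, which vanish. Since $f_P\le2^jf_Q$, we have $2^{-j}\sum_Pf_P^{9/8}\le2^{j/8}f_Q^{9/8}$. Applying Cauchy–Schwarz in $j$ and then in $P$, we get
$$|T|\gamma_f(T)^2\ll\lambda^{9/8}\sum_j2^{-j/8}\sum_{P\in\mathcal D_j(Q)}|P|\frac{(\Delta_Pf)^2}{f_P^{9/8}}.\tag{2.4}$$

For $|\Delta|\le t$, the binomial series shows that
$$t^{7/8}-\tfrac12\big((t+\Delta)^{7/8}+(t-\Delta)^{7/8}\big)\ge\tfrac7{128}\Delta^2t^{-9/8}.$$
Telescoping inside a maximal low interval $Q_0$ gives
$$\sum_{P\subset Q_0}|P|\frac{(\Delta_Pf)^2}{f_P^{9/8}}\ll|Q_0|f_{Q_0}^{7/8}\ll|Q_0|\lambda^{7/8}.$$
The intervals $Q_0$ are disjoint, so the sum of (2.4) over all $T$ with $Q(T)$ low is $O(\lambda^2)$. ∎

## 3. First-entry chains

Let $I$ be an open interval. The open sets $U_k=\bigcup_{g\in\mathcal S^k}gI$ increase to $GI$. Given $w\in GI$, let $n$ be minimal with $w\in U_n$. Write $w=s_n\cdots s_1(z_0)$ with $z_0\in I$ and $s_i\in\mathcal S$, and put $z_k=s_k\cdots s_1(z_0)$. By the minimality of $n$,
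$$z_k\in U_k\setminus U_{k-1}\qquad(1\le k\le n).\tag{3.1}$$

Put $I_0=I$. For $0<k<n$, let $I_k$ be the component of $U_k$ containing $z_k$. It is an interval because $w\notin U_k$. If $n\ge1$, put $I_n=s_nI_{n-1}$. Then
$$s_{k+1}I_k\subset I_{k+1}\qquad(0\le k<n).\tag{3.2}$$
We call $(I_k,z_k)_{0\le k\le n}$ a *first-entry chain from $I$ to $w$*. Let $L_k,R_k$ be the two components of $I_k\setminus\{z_k\}$, and let $d_k=\min(|L_k|,|R_k|)$.

**Lemma 3.1.** *With all indices restricted to $0\le k<n$, the following hold.*

1. *Among the $I_k$ of class $j$, the maximal ones are disjoint. If $I^*$ is one of them, the sum of $d_k$ over the $I_k\subset I^*$ of class $j$ is at most $|I^*|$. In particular, the sum of $d_k$ over one class is at most $1$.*
2. *A family of intervals $B(z_k,r)$ with $r\le d_k$ is separated, provided it has at most one member of each class for each $k$.*
3. *For $\phi\in L^2(\mathbb S^1)$, we have $\sum_kd_k|\phi_{L_k}-\phi_{R_k}|^2\le2\|\phi\|_2^2$.*

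*Proof.* Let $k<l<n$. Since $U_k\subset U_l$, the interval $I_k$ is disjoint from $I_l$ or contained in it. By (3.1), $z_l\notin I_k$. Hence
$$I_k\cap I_l=\varnothing,\quad\text{or}\quad I_k\subset L_l,\quad\text{or}\quad I_k\subset R_l.\tag{3.3}$$

(1) Disjointness follows from (3.3). Each interval of class $j$ in $I^*$ fills more than half of it. So these intervals intersect pairwise and form a nested sequence $I_{k_1}\subset\dots\subset I_{k_m}=I^*$. By (3.3), $d_{k_i}\le|I_{k_i}|-|I_{k_{i-1}}|$ for $i>1$. Also $d_{k_1}\le|I_{k_1}|$. Add these inequalities.

(2) For $k<l$, the distance from $z_l$ to $z_k$ is at least $d_k$. So the members of class $j$ have centers at least $2^{-j-2}$ apart, while their radii are at most $2^{-j-1}$.

(3) The function $h_k=\mathbf 1_{L_k}/|L_k|-\mathbf 1_{R_k}/|R_k|$ has integral zero. For $l>k$, the function $h_l$ is constant on $I_k$ by (3.3). Thus the $h_k$ are orthogonal. Since $\|h_k\|_2^2\le2/d_k$, Bessel's inequality gives the claim. ∎

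We will also use the following observation. Suppose that $G$ has no finite orbit, and that $I$ meets $\Lambda$ and has both endpoints in $\Lambda$. Then
$$GI=\mathbb S^1.\tag{3.4}$$
Indeed, $GI\supset\Lambda$ by minimality, so every gap meets some $gI$. A gap that meets $gI$ is contained in it, because the endpoints of $gI$ lie in $\Lambda$.

## 4. The Lebesgue measure of invariant sets

The goal of this section is the following estimate.

**Proposition 4.1.** *There is $C=C(\mathcal S)$ with the following property. Let $f:\mathbb S^1\to[0,1]$ be measurable and $G$-invariant. For every first-entry chain ending at $w$, there is $r>0$ such that*
$$f_{B(w,r)}\le Cf_{B(z_0,d_0)}.$$

### 4.1. Frames

The Möbius maps $X_\nu(t)=t/(1+\nu t)$ satisfy $X_\mu\circ X_\nu=X_{\mu+\nu}$. Fix a smooth even function $\chi\ge0$ of integral $1$ that is nonincreasing on $[0,\infty[$ and positive exactly on $]-1,1[$. Fix a small constant $0<\tau\le1/100$, depending only on $\mathcal S$ and specified in the next proof.

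A *frame* in $I=\,]a,b[$ is a triple $(z,r,\nu)$ with $z\in I$, $r>0$ and
$$\frac r{z-a}-\nu\le\tau,\qquad\frac r{b-z}+\nu\le\tau.\tag{4.1}$$
These inequalities imply $|\nu|\le\tau$ and $r\le2\tau d\le\tau$. A frame in $I$ is also a frame in every larger interval. Put $T=B(z,2r)$, and define the *density* of the frame by
$$\theta=\int_{-2}^2f(z+rt)\,\chi(X_\nu(t))X_\nu'(t)\,dt.$$
The weight has integral $1$ and is supported in $]-\frac32,\frac32[$. Moreover,
$$f_{\frac14T}\ll\theta\ll f_T.\tag{4.2}$$

For $s\in\mathcal S$, let $\phi$ and $N$ be as in Lemma 2.2, and set
$$\kappa=\frac{\phi_T}{2s'(z)},\qquad e=|I|+\beta_\phi(T)+|N(a)-\kappa|+|N(b)-\kappa|.\tag{4.3}$$
Both quantities are bounded in terms of $\mathcal S$ alone.

**Lemma 4.2.** *There is a frame in $sI$, centered at $s(z)$, whose density $\theta_+$ satisfies*
$$\theta_+\le\theta+Cre\min(\theta,\gamma_f(T)).$$

*Proof.* **Step 1: comparison with a Möbius map.** For $|t|\le2$, put
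$$S(t)=\frac{s(z+rt)-s(z)}{rs'(z)}.$$
Both $S$ and $X_{-r\kappa}$ are $O(r)$-close to the identity in $C^2$. Choose $\tau$ so small that $|r\kappa|\le1/100$ and that the image of $[-2,2]$ under each of them lies between $[-\frac32,\frac32]$ and $[-3,3]$. The two maps agree to first order at $0$, and
$$(S-X_{-r\kappa})''(t)=\frac r{s'(z)}\big(\phi(z+rt)-\phi_T\big)+O(r^2).$$
Integrating and using the definition of $\beta_\phi(T)$, we get $\|S-X_{-r\kappa}\|_{C^{1+1/4}}\ll re$. Compose both maps with $X_{\nu+r\kappa}$, whose $C^3$ norm on $[-3,3]$ is bounded. For $Y_0=X_{\nu+r\kappa}\circ S$, this gives
$$\|Y_0-X_\nu\|_{C^{1+1/4}([-2,2])}\ll re.\tag{4.4}$$
Both $Y_0'$ and $X_\nu'$ are $\asymp1$. So we may fix $A=A(\mathcal S)\ge1/\tau$ such that $q=1+Are$ satisfies $qY_0'\ge X_\nu'$.

**Step 2: the new frame.** Set
$$z_+=s(z),\qquad r_+=\frac{s'(z)r}q,\qquad\nu_+=\frac{\nu+r\kappa}q.$$
By the definition of $N$,
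$$\frac{r_+}{s(z)-s(a)}-\nu_+=\frac1q\left(\frac r{z-a}-\nu+r(N(a)-\kappa)\right)\le\frac{\tau+re}q\le\tau,$$
$$\frac{r_+}{s(b)-s(z)}+\nu_+=\frac1q\left(\frac r{b-z}+\nu-r(N(b)-\kappa)\right)\le\frac{\tau+re}q\le\tau.$$
Thus $(z_+,r_+,\nu_+)$ is a frame in $sI$.

**Step 3: the new density.** Put $Y=qY_0=X_{\nu_+}\circ(qS)$. Since $s(z+rt)=z_++r_+qS(t)$ and $f\circ s=f$, a change of variables gives
$$\theta_+-\theta=\int_{-2}^2f(z+rt)\psi(t)\,dt,\qquad\psi=\chi(Y)Y'-\chi(X_\nu)X_\nu'.$$
We have $Y(0)=X_\nu(0)=0$ and $X_\nu'\le Y'\le(1+Cre)X_\nu'$. Hence $|Y|\ge|X_\nu|$, and so $\chi(Y)\le\chi(X_\nu)$. It follows that $\psi\le Cre\,\chi(X_\nu)X_\nu'$, and therefore $\theta_+-\theta\le Cre\,\theta$.

On the other hand, $\psi$ has integral zero and vanishes near $\pm2$. By (4.4), $\|\psi\|_{C^{1/4}}\ll re$. Thus also $\theta_+-\theta\le Cre\,\gamma_f(T)$. ∎

### 4.2. Summing the errors

Given a first-entry chain, start with the frame $(z_0,\tau d_0,0)$ in $I_0$. Lemma 4.2 and (3.2) produce frames $(z_k,r_k,\nu_k)$ in $I_k$. Let $\theta_k$ be their densities and $T_k=B(z_k,2r_k)$. Then
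$$\theta_{k+1}\le\theta_k+Cr_ke_k\min(\theta_k,\gamma_f(T_k))\qquad(k<n),\tag{4.5}$$
where $e_k$ is given by (4.3) with $s=s_{k+1}$.

**Lemma 4.3.** *We have $\sum_{k<n}r_ke_k^2\ll1$.*

*Proof.* As $\mathcal S$ is finite, we may restrict the sum to the $k$ for which $s_{k+1}$ is a given generator $s$. Let $\phi=s''$. Put $B_{k,i}=B(z_k,2^{-i}d_k)$ for $0\le i\le m_k$, where $B_{k,m_k}$ is the smallest such interval containing $T_k$.

The shorter of $L_k,R_k$ is half of $B_{k,0}$, and the longer is at least half of $I_k$. Use (2.2), and compare successive means along the $B_{k,i}$ by (2.1). This gives
$$e_k\ll|I_k|+\beta_\phi(I_k)+|\phi_{L_k}-\phi_{R_k}|+\sum_{i\le m_k}\beta_\phi(B_{k,i}).$$
We treat the four terms in turn, using $r_k\le d_k$.

By Lemma 3.1(1), $\sum_kd_k|I_k|^2\le\sum_j4^{-j}$. Let $I^*$ run over the maximal intervals of all classes, which form a separated family. The same lemma, (2.1) and Lemma 2.3 give
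$$\sum_kd_k\beta_\phi(I_k)^2\ll\sum_{I^*}|I^*|\beta_\phi(I^*)^2\ll1.$$
The third term is controlled by Lemma 3.1(3).

For the last term, note that $r_k\sum_{i\le m_k}|B_{k,i}|^{-1}\ll1$. By Cauchy–Schwarz,
$$\sum_kr_k\Big(\sum_{i\le m_k}\beta_\phi(B_{k,i})\Big)^2\ll\sum_{k,i}|B_{k,i}|\beta_\phi(B_{k,i})^2.$$
This is bounded by Lemmas 3.1(2) and 2.3. ∎

*Proof of Proposition 4.1.* Let $0\le p<q\le n$, and put $\lambda=\max_{p\le k\le q}\theta_k$. The family $(T_k)_{p\le k<q}$ is separated by Lemma 3.1(2), and $f_{\frac14T_k}\ll\lambda$ by (4.2). Sum (4.5), and apply Cauchy–Schwarz and Lemma 2.4:
$$\lambda\le\theta_p+C_1\lambda\Big(\sum_{p\le k<q}r_ke_k^2\Big)^{1/2},\qquad C_1=C_1(\mathcal S).$$
So $\theta_q\le2\theta_p$ whenever the last sum is at most $(2C_1)^{-2}$.

By Lemma 4.3, the steps $0,\dots,n-1$ split into boundedly many such blocks and boundedly many single steps. By (4.5), a single step multiplies the density by at most a constant. Therefore $\theta_n\ll\theta_0$. By (4.2),
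$$f_{B(w,r_n/2)}\ll\theta_n\ll\theta_0\ll f_{B(z_0,d_0)}.\qquad∎$$

### 4.3. A zero–one law

**Theorem 4.4.** *Suppose that $G$ has no finite orbit. If $A\subset\Lambda$ is measurable and $G$-invariant with $|A|>0$, then $|A|=1$.*

*Proof.* Let $E=\mathbb S^1\setminus A$, $f=\mathbf 1_E$ and $\varepsilon>0$. By the Lebesgue density theorem, there is $t_0\in\,]0,1/4[$ such that infinitely many $x\in A$ satisfy
$$|E\cap B(x,t)|\le\varepsilon t\qquad(0<t\le t_0).$$
Choose three such points in an arc of length $t_0$, and let $I$ be the open interval between the outer two. If $z\in I$ is at distance $d$ from the nearer endpoint $x$, then $B(z,d)\subset B(x,2d)$. Hence $f_{B(z,d)}\le\varepsilon$.

By (3.4) and Proposition 4.1, the circle is covered by open intervals in which $E$ has density at most $C\varepsilon$. A minimal finite subcover has multiplicity at most two. Thus $|E|\le2C\varepsilon$. Let $\varepsilon\to0$. ∎

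## 5. The gaps of an exceptional minimal set

From now on $\Lambda$ is exceptional. Since $|\Lambda|<1$, Theorem 4.4 gives $|\Lambda|=0$.

### 5.1. Counting gaps in one orbit

Fix a gap $J_*$ with orbit $\mathcal O$. Constants may now depend on $J_*$. For $P\in\mathcal O$, choose a shortest word $g_P$ with $g_PJ_*=P$. Its intermediate images of $J_*$ are distinct gaps, so their total length is at most $1$. By Lemma 2.1, there is a closed interval $V$, containing $\overline{J_*}$ in its interior, such that
$$g_P'\asymp|P|\quad\text{and}\quad|(\log g_P')'|\ll1\quad\text{on }V,\qquad P\in\mathcal O.\tag{5.1}$$
For the second bound, note that $|(\log g_P')'|$ is at most $M$ times the sum of the intermediate derivatives.

Put $n_{\mathcal O}(r)=\#\{P\in\mathcal O:|P|\ge r\}$.

**Lemma 5.1.** *We have $\alpha>0$ and $n_{\mathcal O}(r)\ll r^{-\alpha}$.*

*Proof.* Suppose that $m$ elements of $G$ map $V$ into itself with disjoint images and derivatives in $[u,1/2]$. They map $\Lambda\cap V$ into itself, so their attractor lies in $\Lambda$. The standard bound for separated contractions [Fa, Proposition 9.7] gives
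$$\alpha\ge\frac{\log m}{\log(1/u)}.\tag{5.2}$$
Arbitrarily small gaps of $\mathcal O$ accumulate at every point of $\Lambda$. Take two of them near distinct points of $\Lambda\cap\operatorname{int}V$. The corresponding maps $g_P$ show that $\alpha>0$.

By minimality and compactness, there is a finite set $F\subset G$ such that every sufficiently short interval meeting $\Lambda$ is sent into $V$ by an element of $F$. Let $r$ be small, and let $m'$ be the number of $P\in\mathcal O$ with $r\le|P|<2r$. Each of their intervals $g_PV$ contains $P$ and has length $O(r)$, so it meets boundedly many of the others.

We can therefore select $m\gg m'$ disjoint ones that are sent into $V$ by the same $h\in F$. Applying (5.2) to the maps $hg_P$ gives $m'\ll r^{-\alpha}$. Sum over dyadic ranges of lengths. ∎

### 5.2. Finiteness of the number of orbits

Consider the following hypothesis.

**(F)** Either the Dini condition holds, or $\sum_{P\in\mathcal O}|P|^t<\infty$ for some $t<1$.

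**Lemma 5.2.** *Assume (F). There is $K$ such that every open interval $I$ meeting $\Lambda$, with endpoints in $\Lambda$, contains a gap $J\in\mathcal O$ with $\operatorname{dist}(J,\partial I)\le K|J|$.*

*Proof.* By (3.4), there is a first-entry chain from $I$ to a point of $J_*$. Let $J_k\in\mathcal O$ be the gap containing $z_k$. A gap meeting $U_k$ is contained in it. Hence $J_k\subset I_k$, and the $J_k$ are distinct by (3.1). Put
$$\eta_k=\frac{\rho_{I_k}(z_k)}{(s_n\cdots s_{k+1})'(z_k)},\qquad\eta=\min_{k\le n}\eta_k.$$
By Lemma 2.1, $\eta_k\asymp|J_k|/d_k$. It suffices to bound $\eta$ below independently of $I$, since we may then take $J=J_0$.

We have $\eta_n\ge4$. By (2.3) and (3.2), $\eta_{k+1}\le\eta_k\exp(Cd_k\omega(|I_k|))$. Thus
$$\log(4/\eta)\ll\sum_{k<n}d_k\omega(|I_k|).$$
By Lemma 3.1(1), this sum is at most $\sum_j\omega(2^{-j})$. That settles the Dini case.

In the other case, assume $\eta<1$. Use Lemma 3.1(1) for the classes $j<m$, and $d_k\ll|J_k|/\eta$ for the remaining classes. We obtain
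$$\log(4/\eta)\ll\sum_{j<m}\omega(2^{-j})+\frac1\eta\sum_{P\in\mathcal O,\ |P|\le2^{-m}}|P|\ll\sum_{j<m}\omega(2^{-j})+\frac{2^{-m(1-t)}}\eta.$$
Take $m=\lceil\log_2(1/\eta)/(1-t)\rceil$. Since $\omega(2^{-j})\to0$, the right side is $o(\log(1/\eta))$ as $\eta\to0$, uniformly in $I$. Hence $\eta$ is bounded below. ∎

**Proposition 5.3.** *Under (F), there are finitely many orbits of gaps.*

*Proof.* Suppose not, and choose a longest gap in each orbit. The total lengths of the orbits sum to $1$. So for any $\varepsilon>0$, three of the chosen gaps lie in one arc of length $\varepsilon$ and belong to orbits of total length less than $\varepsilon$.

Apply Lemma 5.2 to the interval between the outer two. We obtain $J\in\mathcal O$ with $|J|\le\varepsilon$, and an outer gap $P$ with $\operatorname{dist}(J,P)\le K|J|$. The interval $W$ spanned by $J$ and $P$ has length at most $(K+2)\max(|J|,|P|)$. Let $s_n\cdots s_1$ be a shortest word sending $J$ to $J_*$, and put $g_k=s_k\cdots s_1$. The gaps $g_kJ$ are distinct.

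*Case 1: $|P|\le|J|$.* Fix $r_1\in\,]0,|J_*|]$, independent of $\varepsilon$, such that the gaps shorter than $r_1$ have total length at most $c_0/(K+1)$. Let $l$ be the first index with $|g_lJ|\ge r_1$. Lemma 2.1 gives $\varkappa(g_l,W)\le M+1$. Hence
$$|g_lP|/|P|\ge e^{-M-1}r_1/\varepsilon.$$
For small $\varepsilon$, this contradicts the choice of $P$ as a longest gap in its orbit.

*Case 2: $|P|>|J|$.* Let $l\le n$ be maximal such that $g_0P,\dots,g_{l-1}P$ are distinct. Their total length is less than $\varepsilon$. For small $\varepsilon$, Lemma 2.1 gives $\varkappa(g_k,W)\ll_K\varepsilon$ for all $k\le l$.

Suppose $l<n$. Then $g_lP=g_kP$ for some $k<l$. The maps $g_k$ and $g_l$ agree at the endpoints of $P$. On $W$, both have derivative $(1+O_K(\varepsilon))|g_kP|/|P|$. Every point of $J$ is within $(K+1)|J|$ of an endpoint of $P$, so
$$\sup_J|g_k-g_l|\ll_K\varepsilon|g_kJ|.$$
For small $\varepsilon$, the distinct gaps $g_kJ$ and $g_lJ$ would then intersect, which is impossible.

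Hence $l=n$. But then $|J_*|=|g_nJ|\le2|g_nP|\le2\varepsilon$, which is false for small $\varepsilon$. ∎

**Corollary 5.4.** *Let $0<t<1$. If every orbit $\mathcal O$ of gaps satisfies $n_{\mathcal O}(r)\ll_{\mathcal O}r^{-t}$, then $\mathrm{Cov}(\Lambda,r)\ll r^{-t}$.*

*Proof.* Hypothesis (F) holds, with any exponent in $]t,1[$. So there are finitely many orbits, and there are $O(r^{-t})$ gaps of length at least $r$ in total. Since $|\Lambda|=0$, the $r$-neighborhood of $\Lambda$ has measure
$$\sum_{P\text{ gap}}\min(|P|,2r)\ll r^{1-t}.$$
The covering bound follows. ∎

## 6. The dynamical critical exponent

In this section $G$ is locally discrete. Then no sequence of nontrivial elements, *distinct or not*, converges in $C^1$ to the identity on an open interval meeting $\Lambda$. Indeed, a nontrivial element equal to the identity on an interval has pairwise distinct powers.

### 6.1. Stabilizers of gaps

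**Lemma 6.1.** *The stabilizer $H$ of a gap $J_*$ is infinite cyclic. Its generator has no fixed point immediately to the right of $\overline{J_*}$.*

*Proof.* Place the right endpoint of $J_*$ at $0$. Then $\Lambda$ accumulates at $0$ from the right.

**Step 1: generators.** By Schreier's lemma, $H$ is generated by the symmetric set
$$\Sigma=\{g_{sP}^{-1}sg_P:s\in\mathcal S,\ P\in\mathcal O\}.$$
By (5.1), the functions $\log k'$, $k\in\Sigma$, are uniformly bounded and uniformly Lipschitz on a fixed neighborhood of $0$. If $\Sigma$ were infinite, Arzelà–Ascoli would give distinct $k_i\in\Sigma$ with $k_i^{-1}k_{i+1}\to\mathrm{id}$ in $C^1$ near $0$. So $\Sigma$ is finite.

Next, $H$ has no common fixed point $y>0$ close to $0$. Indeed, we may take such a point in $\Lambda$, replacing it by the left endpoint of its gap if necessary. Every $g\in G$ has the form $g_Pk$ with $k\in H$, so $|g(]0,y[)|\ll y$. By (3.4), one of these images contains $J_*$. Thus $y\gg1$.

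**Step 2: some $k\in\Sigma$ has no fixed point immediately to the right of $0$.** Suppose instead that the fixed points of every $k\in\Sigma$ accumulate at $0^+$. Then $k'(0)=1$ for all $k\in\Sigma$.

Let $y\in\Lambda$ tend to $0^+$. Among the components containing $y$ of the sets $\{t:k(t)\ne t\}$, $k\in\Sigma$, choose a longest one, $D=\,]a,b[$. Say it belongs to $k_1$, with $u=k_1-\mathrm{id}>0$ on $D$. Then $a\in\Lambda$, $a>0$ and $b\to0$. By Step 1, some $k_2\in\Sigma$ has $c=k_2(a)>a$. We have $c<b$, since otherwise $k_2$ would have a longer component containing $y$.

For a gap $P\subset D$, put $v(P)=|P|/u(\inf P)\le1$. Let $v^*>0$ be the supremum of these numbers. The powers of $k_1$ have bounded distortion on its fundamental domains in $D$, so $v(k_1^jP)\asymp v(P)$ for $j\in\mathbb Z$. Hence some gap $P\subset[c,k_1c]$ has $v(P)\gg v^*$.

On the intervals involved, $k_1'$ and $k_2'$ are $1+o(1)$. So $|P|\gg v^*u(c)$ and $u(c)=o(c-a)$. The gap $P'=k_2^{-1}P$ lies in $]a,a+2u(c)[\,\subset D$. It satisfies $|P'|\ge|P|/2$ and $u(\inf P')=o(u(c))$. Therefore $v(P')>v^*$ for small $y$, a contradiction.

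**Step 3: a lower bound on displacement.** Let $h\in H$ be any element with $h(t)<t$ on some $]0,\varepsilon]$. One exists by Step 2. We claim that there is $\eta>0$ such that every nontrivial $k\in H$ satisfies
$$|k(t)-t|\ge\eta\,(t-h(t))\quad\text{for all sufficiently small }t>0.\tag{6.1}$$

Otherwise, for each $i$ there is $k_i\ne\mathrm{id}$ violating this with $\eta=1/i$ at arbitrarily small points. In particular $|k_i'(0)-1|\le1/i$. The interval $W=\,]h^3(\varepsilon),h(\varepsilon)[$ meets $\Lambda$. Choose a violating point in some $h^{m_i}W$, with $m_i$ so large that $|k_i'-1|\le2/i$ on $h^{m_i}W$. Then $k_i$ moves every point of this interval by $o(|h^{m_i}W|)$.

The functions $\log(h^m)'$, $m\ge0$, are uniformly Lipschitz on $[h^4(\varepsilon),\varepsilon]$, because the iterates of this interval have bounded overlap. It follows that $h^{-m_i}k_ih^{m_i}\to\mathrm{id}$ uniformly on $W$. By the chain rule, the convergence is in $C^1$. This contradicts local discreteness.

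**Step 4: conclusion.** By (6.1), comparison of germs at $0^+$ is a bi-invariant total order on $H$. For $t'\in[h(t),t]$ we have
$$t'-h(t')\ge\min(1,\inf h')\,(t-h(t)).$$
So (6.1) gives an integer $m$, depending only on $h$, such that $k^m<h$ for every $k<\mathrm{id}$. As $h<\mathrm{id}$ was arbitrary, the order is Archimedean. By Hölder's theorem, $H$ embeds in $\mathbb R$ as an ordered group. The image is discrete because $m$ does not depend on $k$. ∎

### 6.2. Upper bound for the critical exponent

We use the following theorem of Margulis and Ghys [Gh, §5.2]. Suppose that a group of orientation-preserving homeomorphisms acts minimally on a circle and is not conjugate to a group of rotations. Then it commutes with a finite cyclic group $Z$ acting freely, such that every closed arc injecting into the quotient by $Z$ can be mapped into any nonempty open set.

**Lemma 6.2.** *Every open interval $B$ meeting $\Lambda$ contains gaps $J_1,J_2\in\mathcal O$ with the following property. If $h_i$ generates the stabilizer of $J_i$, then $h_1^m,h_2^m$ freely generate a free group for some $m\ge1$.*

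*Proof.* Choose $J_1\in\mathcal O$ with $\overline{J_1}\subset B$. Collapse the closures of all gaps to obtain a minimal action on a circle. There, the fixed set $F$ of $h_1$ is nonempty and, by Lemma 6.1, proper. So the theorem above applies, and $F$ is $Z$-invariant.

By Lemma 6.1, there is an open arc $W$ disjoint from $F$ whose preimage lies in $B$. Choose a closed arc $A$ that injects into the quotient by $Z$, contains the image of $J_1$, and satisfies $ZA\supset F$. Take $g\in G$ with $gA\subset W$.

Then $J_2=gJ_1\subset B$. The fixed set $gF$ of $h_2=gh_1g^{-1}$ lies in $ZW$, so it is disjoint from $F$. Choose disjoint open neighborhoods $O_1,O_2$ of $F,gF$. For all large $|j|$, the map $h_i^j$ sends the complement of $O_i$ into $O_i$. The ping-pong lemma applies. ∎

**Proposition 6.3.** *If $G$ is locally discrete, then $\delta(G)\le\alpha$.*

*Proof.* Let $B,J_i,h_i,m$ be as in Lemma 6.2. Form the bipartite graph with vertex set $G/\langle h_1^m\rangle\sqcup G/\langle h_2^m\rangle$, and with one edge for each $g\in G$, joining its two cosets. A cycle would give a nontrivial relation between $h_1^m$ and $h_2^m$. So this graph is a forest.

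If $g'\ge r$ on $B$, then $|gJ_i|\ge r|J_i|$ for $i=1,2$. Each gap in $\mathcal O$ corresponds to $m$ vertices on each side. By Lemma 5.1, all these edges have their endpoints in a set of $O_B(r^{-\alpha})$ vertices. A finite forest has no more edges than vertices. Hence
$$\#\{g\in G:g'|_B\ge r\}\ll_Br^{-\alpha}.$$

For fixed $\varepsilon$, every $B(x,\varepsilon)$ with $x\in\Lambda$ contains one of finitely many intervals $B(x_i,\varepsilon/2)$ with $x_i\in\Lambda$. The proposition follows. ∎

## 7. Proofs of the main results and further discussions

*Proof of Theorem 1.2.* Apply Theorem 4.4 with $\Lambda=\mathbb S^1$. ∎

*Proof of the Main Theorem.* Item (3) follows from Theorem 4.4 and Lemma 5.1. Item (5) follows from Lemma 5.1 and Proposition 5.3. Item (1) is trivial if $\alpha=1$. If $\alpha<1$, it follows from Lemma 5.1 and Corollary 5.4.

For (2), suppose first that $G$ is not locally discrete. Then infinitely many elements have derivative at least $1/2$ on one open interval meeting $\Lambda$, so $\delta(G)=+\infty$.

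If $G$ is locally discrete, Proposition 6.3 gives $\delta(G)\le\alpha$. Suppose that $\delta(G)<t<\alpha$. For any orbit $\mathcal O$, the elements $g_P$ are distinct and satisfy (5.1) on a neighborhood of a point of $\Lambda$. Thus $n_{\mathcal O}(r)\ll_{\mathcal O}r^{-t}$. Corollary 5.4 then gives $\alpha\le t$, a contradiction.

For (4), put $p=k/(k+1)$. By symmetry, and after inverting $g$ if necessary, assume that $x=0$ and $0<z-g(z)\ll z^{k+1}$ for small $z>0$. Take a small $x_0>0$ in $\Lambda$, and set $x_n=g^n(x_0)$ and $\ell_n=x_n-x_{n+1}$. For $D\subset\mathbb S^1$, define
$$\mathfrak m(D)=\liminf_{r\to0}r^p\,\mathrm{Cov}(\Lambda\cap D,r).$$
This quantity is superadditive on disjoint compact sets.

The points $x_n$ are $r$-dense in $[0,cr^{1/(k+1)}]$ for some $c>0$ and all small $r$. So $\mathfrak m$ is positive on every neighborhood of $0$. By minimality, it is positive on every neighborhood of any point of $\Lambda$.

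Choose a compact interval $D\subset[x_2,x_0]$ that is a neighborhood of $x_1$ and has disjoint forward iterates. By bounded distortion, $(g^n)'\asymp\ell_n$ on $D$. Since $\ell_n\ll x_n^{k+1}$,
$$\mathfrak m(\mathbb S^1)\ge\sum_n\mathfrak m(g^nD)\gg\sum_n\ell_n^p\gg\sum_n\frac{\ell_n}{x_n}.$$
The last series diverges, because $\prod_{n<m}(1-\ell_n/x_n)=x_m/x_0\to0$. If $\alpha\le p$, item (1) would give $\mathfrak m(\mathbb S^1)<\infty$. Hence $\alpha>p$. ∎

**Remark 7.1.** Item (1) fails without finite generation, for a reason familiar from infinite iterated function systems [MU]. On $\mathbb R\cup\{\infty\}$, let $c_n=1/\log n$ for $n\ge3$. Let $D_n^\pm$ be the closed interval of radius $\varrho_n$ about $\pm c_n$, and put
$$g_n(x)=c_n-\frac{\varrho_n^2}{x+c_n}.$$
Choose the radii so small that the intervals are disjoint, and that $g_n^{\pm1}$ has derivative at most $16^{-n}$ on all of them except $D_n^\mp$.

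The $g_n$ generate a Schottky group whose limit set is an exceptional minimal set. Apart from the orbit of $0$, this set is covered at every depth by the usual cylinder intervals. Since $2\sum_{n\ge3}4^{-n}<1$, its Hausdorff dimension is at most $1/2$. It meets every $D_n^+$, so its box dimension is $1$.
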